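\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\W}{\wedge}
\newcommand{\f}{\varphi}
\newcommand{\fb}{\bar\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\SU}{{\rm SU}}
\newcommand{\G}{{\rm G}}
\newcommand{\Su}{{\mathbb S}^1}
\newcommand{\St}{{\mathbb S}^3}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

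\title[Singularities of the Laplacian flow]{Finite-time singularities of the Laplacian flow starting from symplectic half-flat structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E99, 53C10, 53C29}
\keywords{Laplacian flow, $\G_2$-structure, symplectic half-flat structure, singularity, soliton}

\begin{document}

\begin{abstract}
We prove that the Laplacian flow of closed $\G_2$-structures can become singular in finite time on a compact manifold, even when it starts from the Riemannian product of a circle and a symplectic half-flat 6-manifold. Hence the immortality theorem of Fino and Raffero does not extend to all symplectic half-flat structures, although we show that it extends to all locally homogeneous ones. Our initial data exist on every Calabi--Yau threefold containing a special Lagrangian sphere, and they are cohomologous to the torsion-free $\G_2$-structure. The singularity is of Type I, and it is modelled on a new warped shrinking soliton on $T\St\times\R$.
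\end{abstract}

\maketitle

\section{Introduction}
A compact Ricci flow with positive scalar curvature must become singular in finite time. No such mechanism is available for Bryant's {\em Laplacian flow} \cite{Bry}
\[
\tfrac{\partial}{\partial t}\f(t)=\Delta_{\f(t)}\f(t),\qquad d\f(t)=0,
\]
which evolves closed $\G_2$-structures on a 7-manifold. Here the scalar curvature is never positive, the volume form grows pointwise, and compact shrinking solitons do not exist. On a compact manifold there is a unique solution for a short time \cite{BX}, and it continues while its curvature is bounded \cite{LW1}.

Let $M$ be a compact 6-manifold with an $\SU(3)$-structure $(\omega,\psi)$ which is {\em symplectic half-flat}, that is, $d\omega=0$ and $d\psi=0$. For a constant $a>0$, the 3-form
\begin{equation}\label{product}
\f=a\,\omega\W ds+\psi
\end{equation}
is a closed $\G_2$-structure on $M\times\Su$ inducing a product metric. The main theorem of Fino and Raffero \cite[Sect.~5]{FR} states that the flow starting from \eqref{product} is immortal if the torsion form $w_2^-=d^*\psi$ is an eigenform of the Laplacian, $dw_2^-\W w_2^-=0$, and $|w_2^-|$ and $|dw_2^-|$ are constant. One would like to know whether immortality holds without these hypotheses.

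Later results on compact manifolds point towards long-time existence. It holds near torsion-free structures \cite{LW2,LiLi}, for semi-flat coassociative fibrations \cite{LaLo}, for hypersymplectic data as long as the torsion is bounded \cite{FY}, and for the structures on $M\times\Su$ defined by a K\"ahler form and a holomorphic volume form \cite{PS}. Finite-time singularities are known on noncompact manifolds, thanks to the shrinking solitons of Lauret \cite{Lau}, Fowdar \cite{Fow}, and Haskins and Nordstr\"om \cite{HN}. To our knowledge, no compact example of any kind has been found; see \cite{HY,Kha} for recent accounts of the theory.

In this paper we answer the question in the negative. {\em Every compact Calabi--Yau threefold containing a special Lagrangian 3-sphere carries a symplectic half-flat structure for which the flow starting from \eqref{product} has a Type I singularity in finite time. The initial datum is cohomologous to a torsion-free $\G_2$-structure} (Theorem \ref{main}).

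Section \ref{prelim} fixes the notation and writes the flow as a parabolic system for a 2-form. In Section \ref{solsect}, a shooting argument with two parameters gives a warped shrinking soliton on $T\St\times\R$ (Theorem \ref{soliton}). In Section \ref{compsect}, we insert it into $M\times\Su$ and show that nearby data form the same singularity if they satisfy finitely many equations. This follows the strategy used by Stolarski \cite{Sto} for the Ricci flow and by Lee and Zhao \cite{LZ} for the mean curvature flow, but our argument does not need a self-adjoint linearization. In Section \ref{warpsect}, we solve these equations within the class of warped structures. In Section \ref{prodsect}, we use Nash's spirals \cite{Nas} to show that every flow with warped initial datum is approximated by flows starting from products (Theorem \ref{approx}), and we deduce the main result. The last section gives examples, and shows that the flow is immortal for all locally homogeneous symplectic half-flat data.

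\section{Preliminaries on SU(3)-structures and the Laplacian flow}\label{prelim}

\begin{notation}
We work on $M\times\R$, with coordinate $s$ on $\R$. All tensors are invariant under translations in $s$, and all diffeomorphisms commute with them, so everything descends to $M\times\Su$. Supports and integrals are taken in $M$. A {\em family} is parametrized by $z$ in a closed disc $\D$ and is continuous in the $C^\infty$ topology. Limits of families are uniform in $z$. We write $\Delta=\operatorname{tr}\nabla^2$.
\end{notation}

\subsection{Closed warped G$_{\mathbf2}$-structures}
Let $\varpi$ be a symplectic form on $M^6$. A closed stable 3-form $\psi$ inducing an almost complex structure $J$ is {\em adapted} if $\varpi\W\psi=0$ and $\varpi(\cdot,J\cdot)>0$. We put
\[
\psi_-=J\psi,\qquad \nu(\psi)=\psi\W\psi_-,\qquad f^3\nu(\psi)=\tfrac23\varpi^3,\qquad \omega=f^{-1}\varpi .
\]
Then $(\omega,\psi)$ is an $\SU(3)$-structure, with metric $h$, and $\f=\varpi\W ds+\psi$ is a closed {\em warped} $\G_2$-structure, with metric $h+f^2ds^2$ (see \cite{FR}). It has the form \eqref{product}, with $(\omega,\psi)$ symplectic half-flat, exactly when $f$ is constant.

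For $\sigma\in\Omega^3(M)$, define $\beta[\sigma]\in\Omega^2(M)$ by $\beta[\sigma]\W\varpi=d\sigma$. Then $\psi+d\beta[\sigma]$ is adapted whenever $d\beta[\sigma]$ is small.

A unit covector $e^1$ can be completed to an orthonormal coframe in which
\[
\omega=e^{12}+\omega_1,\qquad \psi=e^1\W\omega_2-e^2\W\omega_3,\qquad \psi_-=e^1\W\omega_3+e^2\W\omega_2,
\]
where $\omega_1=e^{34}+e^{56}$, $\omega_2=e^{35}-e^{46}$ and $\omega_3=e^{36}+e^{45}$. Let $\Lambda^-$ be the space of anti-self-dual 2-forms in $e^3,\dots,e^6$. As $e^1$ varies, these spaces span the summand $\Lambda^2_8$ in $\Lambda^2=\R\omega\oplus\Lambda^2_6\oplus\Lambda^2_8$. If $\gamma\in\Lambda^-$ and $|\gamma|^2=2a^2<2$, then $\omega_1$, $(\omega_2+\gamma)/\sqrt{1-a^2}$, $\omega_3$ have the same wedge products as $\omega_1,\omega_2,\omega_3$. Hence
\begin{equation}\label{volloss}
\nu(\psi+e^1\W\gamma)=\sqrt{1-a^2}\;\nu(\psi).
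\end{equation}

Let $\Theta$ be a function without critical points on an open set, and take $e^1=d\Theta/|d\Theta|$. Let $\gamma(\vartheta)=\cos\vartheta\,\gamma_1+\sin\vartheta\,\gamma_2$, where $\gamma_1,\gamma_2$ are compactly supported sections of $\R\omega_2\oplus\Lambda^-$. The associated {\em wave} of frequency $\lambda$ is
\[
\sigma^\lambda=-\mu^{-2}f\,e^2\W\gamma(\lambda\Theta),\qquad \mu=\lambda|d\Theta|.
\]
Since $\gamma\W\varpi=f\,e^{12}\W\gamma$, we have
\begin{equation}\label{wave}
\beta[\sigma^\lambda]=-\mu^{-1}\gamma'(\lambda\Theta)+O(\lambda^{-2}),\qquad d\beta[\sigma^\lambda]=e^1\W\gamma(\lambda\Theta)+O(\lambda^{-1}).
\end{equation}
Each derivative of the remainders costs a factor $\lambda$.

\subsection{The flow as an equation for a 2-form}
The torsion of a closed $\G_2$-structure is $\tau(\f)=d^*\f\in\Omega^2_{14}$. It satisfies $d{*\f}=\tau\W\f$, $\Delta_\f\f=d\tau$ and ${\rm Scal}=-\frac12|\tau|^2$, see \cite{Bry}. We use a variant of the gauge of Bryant and Xu \cite{BX}.

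The linearization of $\f\mapsto*\f$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$. So the linearization of $\tau$ in a closed direction $\chi$ has principal part $-d^*\chi+d^*(\frac73\pi_1+2\pi_7)\chi$. By Schur's lemma, the $\Lambda^2_{14}$-component of the second term agrees to top order with that of $d\,a(\chi)$, where the 1-form $a(\chi)$ is a fixed multiple of $\pi_7\chi\in\Lambda^3_7\cong\Lambda^1$. The summand $\Lambda^2_7$ consists of the forms $\iota_V\f$. Put $G(\beta)=-a(d\beta)-d^*\beta$. It follows that there is a vector $V(\chi)$, a universal linear function of $\nabla\chi$, such that
\[
\beta\longmapsto D\tau(d\beta)+\iota_{V(d\beta)}\f+dG(\beta)
\]
has principal part $\Delta\beta$.

A {\em background} consists of closed $\G_2$-structures $\fb(t)$, vector fields $W(t)$ and 2-forms $E(t)$ such that $\partial_t\fb=d(\tau(\fb)+\iota_W\fb-E)$. We define $V$, $G$, $\nabla$ and all norms using $\fb$, put $\f=\fb+d\beta$, and consider the equation
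\begin{equation}\label{eq}
\begin{split}
\partial_t\beta&=\tau(\f)-\tau(\fb)+\iota_Wd\beta+\iota_{V(d\beta)}\f+dG(\beta)+E\\
&\eqqcolon L\beta+\cQ(\beta)+E.
\end{split}
\end{equation}
The linear part is $L=\Delta+(\text{lower order terms})$. Schematically,
\[
\cQ(\beta)=q_1(d\beta)*\nabla d\beta+q_2(d\beta)*\tau(\fb),
\]
where $q_i$ is a universal smooth function vanishing to order $i$ at $0$. Thus \eqref{eq} is strongly parabolic while $d\beta$ is small. Short-time existence, uniqueness, regularity and continuous dependence are then standard. A solution satisfies $\partial_t\f=\Delta_\f\f+\mathcal L_{W+V}\f$, so it is a Laplacian flow up to diffeomorphisms.

\section{A warped shrinking soliton}\label{solsect}

\subsection{Invariant structures}
Let $Y=T\St=\{(p,q)\in\R^4\times\R^4 : |p|=1,\ p\cdot q=0\}$. Invariant symplectic half-flat structures on $Y$ were studied in \cite{PR}; here $f$ is allowed to vary. Put $P=|q|$ and $\ell=\log P$, and denote $d/d\ell$ by a dot. Complete $p$ and $\mathsf n_0=q/P$ to an oriented orthonormal basis $p,\mathsf n_0,\mathsf n_1,\mathsf n_2$. Set $\alpha^i=\mathsf n_i\cdot dp$, $v^i=\mathsf n_i\cdot d\mathsf n_0$ and $\varsigma=v^1\W\alpha^2+\alpha^1\W v^2$. Then
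\begin{gather*}
d\alpha^0=v^1\W\alpha^1+v^2\W\alpha^2,\qquad d\alpha^{12}=-dv^{12}=\alpha^0\W\varsigma,\\
d\varsigma=2\alpha^0\W(v^{12}-\alpha^{12}).
\end{gather*}
For positive functions $A(P),B(P)$ with positive derivatives, let
\begin{equation}\label{ansatz}
\varpi=d(P\alpha^0),\qquad \psi=d(A\,v^{12}-B\,\alpha^{12}),
\end{equation}
and put $Q=A+B$ and $n=(\dot A\dot B/Q)^{1/3}$.

\begin{lemma}\label{cohom}
The form $\psi$ is adapted. For $\f=\varpi\W ds+\psi$ and $W=-2\nabla\log f$, we have
\[
n^2\,(\tau+\iota_W\f)=\Big(\ddot A-3\dot A+\frac{2\dot A^2}{Q}\Big)v^{12}-\Big(\ddot B-3\dot B+\frac{2\dot B^2}{Q}\Big)\alpha^{12}.
\]
If $A/P^3$ and $B/P$ are smooth positive functions of $P^2\ge0$, then $\f$ is a smooth $\G_2$-structure across $P=0$.
\end{lemma}
\begin{proof}
Let $du=n\,d\ell$, and denote $d/du$ by a prime. Put $x^2=A'$, $y^2=B'$, $c=Q/(xy)$ and $f=P/(xy)$. The definition of $n$ gives $fc=P'$. Therefore
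\[
\varpi=f(c\,du\W\alpha^0+xy\,d\alpha^0),\quad \psi=\Re\,(du+ic\alpha^0)\W(xv^1+iy\alpha^1)\W(xv^2+iy\alpha^2),
\]
so $\psi$ is adapted, with warping function $f$.

Let $\Omega_1=x^2v^{12}$, $\Omega_2=-y^2\alpha^{12}$ and $\Omega_3=fc\,\alpha^0\W ds$, so that $\iota_{\partial_u}\f=\sum\Omega_i$. Differentiating $*\f=\frac12\omega^2+f\psi_-\W ds$, we obtain
\[
d{*\f}=-du\W(\tau_1\,\Omega_2\W\Omega_3+\tau_2\,\Omega_1\W\Omega_3+\tau_3\,\Omega_1\W\Omega_2),
\]
where
\[
\tau_1=\frac{2A'}{Q}-(\log P'B')',\quad \tau_2=\frac{2B'}{Q}-(\log P'A')',\quad \tau_3=\frac{2P'}{P}-(\log A'B')'=\frac{2f'}{f}.
\]
Since $A'B'P'=PQ$, we have $\sum\tau_i=0$, and hence $\tau=\sum\tau_i\Omega_i$. Now $W=-\tau_3\partial_u$ and $n(\tau_1-\tau_3)=\ddot A/\dot A-3+2\dot A/Q$. The same holds for $\tau_2$ and $B$, and the formula follows.

Finally, $P\alpha^0$, $P\alpha^{12}$ and $P^3v^{12}$ are polynomial in $p,q,dp,dq$. Along $P=0$, in an orthonormal basis of $T_p\St$, we get $\varpi=\sum dq_j\W dp_j$ and $\psi=\Re\bigwedge_j(c_1dq_j+ic_2dp_j)$, with $c_1,c_2>0$.
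\end{proof}

\subsection{The soliton}
Given $k>0$ and $t<0$, put $A_t(P)=|t|^{3/2}A(|t|^{-3/(2k)}P)$, and define $B_t$ in the same way. Let $\Phi_t$ be the corresponding $\G_2$-structure. The dilations $D_a(p,q,s)=(p,a^{3/k}q,a^{3-3/k}s)$ satisfy
\begin{equation}\label{selfsim}
D_a^*\Phi_{a^2t}=a^3\Phi_t.
\end{equation}

\begin{theorem}\label{soliton}
There exist $k\in[1,3]$ and functions $A,B$ such that
\begin{enumerate}[{\rm i)}]
\item $\Phi_t$ is smooth on $Y\times\R$, is not torsion-free, and solves $\partial_t\Phi_t=d(\tau+\iota_W\Phi_t)$;
\item on $P>0$, the functions $A_t,B_t$ extend smoothly to $t=0$, where they equal $A_\infty P^k$ and $B_\infty P^k$, with $A_\infty,B_\infty>0$.
\end{enumerate}
In particular, $\Phi_{-1}$ is a shrinking Laplacian soliton.
\end{theorem}
\begin{proof}
By Lemma \ref{cohom}, we must solve $\ddot A-3\dot A+2\dot A^2/Q=N(\dot A-kA)$ and the same equation for $B$, where $N=\frac3{2k}n^2$. In the variables
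\[
\xi=\dot A/A,\qquad \eta=\dot B/B,\qquad \theta=A/Q,\qquad R=\tfrac3{2k}(AB/Q)^{2/3},
\]
we have $N=R(\xi\eta)^{2/3}$, and the system reads
\begin{equation}\label{ode}
\begin{aligned}
\dot\xi&=\xi\big(3-(1+2\theta)\xi\big)+N(\xi-k), &\quad \dot\theta&=\theta(1-\theta)(\xi-\eta),\\
\dot\eta&=\eta\big(3-(3-2\theta)\eta\big)+N(\eta-k), &\quad \dot R&=\tfrac23R\big((1-\theta)\xi+\theta\eta\big).
\end{aligned}
\end{equation}
A solution with $\xi,\eta,R>0$ and $0<\theta<1$ determines $A,B$ by $(1-\theta)A=\theta B=(2kR/3)^{3/2}$.

The rest point $(\xi,\eta,\theta,R)=(3,1,0,0)$ has eigenvalues $-3,-3,2,2$. By Poincar\'e's theorem, the flow on its unstable manifold is analytically linearizable. Thus, for $(k,\kappa)\in[1,3]\times[0,1]$, there is a solution analytic in $P^2=e^{2\ell}$ with
\[
\theta=\kappa P^2+O(P^4),\qquad R=(1-\kappa)P^2+O(P^4),
\]
and it depends continuously on $(k,\kappa)$. For $0<\kappa<1$ it satisfies the smoothness condition of Lemma \ref{cohom}. Substitution in \eqref{ode} gives
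\begin{equation}\label{edges}
\eta=1+\tfrac25\kappa P^2+O(P^4)\ \text{ if }k=1,\qquad \xi=3-\tfrac{18}5\kappa P^2+O(P^4)\ \text{ if }k=3.
\end{equation}
If $\kappa=0$, then $\theta\equiv0$ and
\[
\dot\xi=(N-\xi)(\xi-3)+N(3-k),\qquad \dot\eta=(N-3\eta)(\eta-1)-N(k-1).
\]
By variation of constants,
\begin{equation}\label{bottom}
\xi\ge3\quad\text{and}\quad\eta\le1\qquad\text{if }\kappa=0.
\end{equation}

{\em Step 1: a stopping rule.} Fix $R_0>0$, and let $1<k<3$ and $\kappa<1$. Stop the solution when one of the equalities $\xi=k$, $\eta=k$, $\eta=0$, $R=R_0$ first holds. Until then, $\theta$ and $R$ are nondecreasing. Also $\xi$ is bounded, because $\dot\xi\le3\xi-\xi^2+C\xi^{5/3}$. In the variable $\upsilon=\eta^{1/3}$ the system is smooth across $\eta=0$, where $3\dot\upsilon=-kR\xi^{2/3}<0$. The stopping time is finite. Otherwise $\dot R\ge\frac23R\eta$ would force $\liminf\eta=0$, and $\upsilon$ decreases at a definite rate once it is small.

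Every equality holding at the stopping time is reached transversally. This is clear for $\upsilon=0$ and for $R=R_0$. The functions $\xi-k$ and $k-\eta$ satisfy linear equations of the form $\dot y=c(\ell)y+g(\ell)$, with sources
\[
g=k\big(3-(1+2\theta)k\big)\qquad\text{and}\qquad g=k\big((3-2\theta)k-3\big).
\]
Both sources are nonincreasing. A positive $y$ can reach $0$ only after $g$ has become negative, and then $\dot y=g<0$ at the zero. Consequently, the value
\[
\Gamma=(\Gamma_1,\Gamma_2,\Gamma_3)=\big(\xi-k,\ k-\eta,\ \eta\,(R_0-R)\big)
\]
at the stopping time is continuous in $(k,\kappa)$. At least one of its components vanishes.

{\em Step 2: there is $\kappa_0\in(0,1)$ such that, for all large $R_0$, we have $\Gamma_3(k,\kappa_0)>0$ for every $k$.} If not, there are $\kappa_j\to1$, $k_j\to k$ and $R_{0,j}\to\infty$ with $\Gamma_3=0$. The solution with $\kappa=1$ has $R\equiv0$. Up to a shift of $\ell$, it is given by Stenzel's structure \cite{Ste}
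\begin{equation}\label{stenzel}
A=\int_0^u\sinh^2,\qquad B=\int_0^u\cosh^2,\qquad P^3=3\int_0^u\sinh^2\cosh^2,
\end{equation}
as one checks from $\dot A/P^3=\cosh^{-2}u$, $\dot B/P^3=\sinh^{-2}u$ and $Q=\sinh u\cosh u$. It tends to the rest point $(\frac32,\frac32,\frac12,0)$. The inequalities $\xi\ge k\ge\eta$ pass to the limit, so $k=\frac32$.

This rest point is attracting in $(\xi,\eta,\theta)$, with eigenvalues $-3,-\frac32,-\frac32$. For $k=\frac32$, its unstable manifold is the line $\xi=\eta=\frac32$, $\theta=\frac12$. After shifts of $\ell$, our solutions therefore converge locally uniformly on $\R$ to this line, with $N=e^\ell$. The functions $D=\xi-\eta>0$ and $\delta=\theta-\frac12$ solve the linear system
\[
\dot D=(3+N-2\xi-2\eta)D-2(\xi^2+\eta^2)\delta,\qquad \dot\delta=\theta(1-\theta)D.
\]
Normalize $(D,\delta)$ at $\ell=0$ and pass to the limit. We get a nonzero solution of $\dot D=(N-3)D-9\delta$, $\dot\delta=D/4$ on $\R$, with $D\ge0$. Then $H=e^{3\ell/2}D$ satisfies
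\[
\tfrac{d}{d\ell}\big(e^{-N}\dot H\big)=-\tfrac12Ne^{-N}H .
\]
So $H$ is a nonnegative concave function of $\int_0^\ell e^N$, a variable which ranges over all of $\R$. Hence $H$ is constant, and the equation gives $H=0$. Thus $D=\delta=0$, a contradiction.

{\em Step 3: $\Gamma$ has a zero.} We claim that $\Gamma_1>0$ for $k$ near $1$ and all $\kappa\le\kappa_0$. Indeed, let $(k_j,\kappa_j)\to(1,\kappa)$. If $\kappa>0$, then by \eqref{edges} the solutions stop while $\xi>2$, for large $j$. If $\kappa=0$, the same follows from \eqref{bottom}, because the limit solution crosses $R=R_0$ or $\upsilon=0$. In the same way, $\Gamma_2>0$ for $k$ near $3$.

The closed sets $\{\Gamma_i=0\}$ cover the rectangle $[1+\epsilon,3-\epsilon]\times[0,\kappa_0]$. For small $\epsilon$, the first misses the left side. The second misses the right side and, by \eqref{bottom}, the bottom. The third misses the top. By the Knaster--Kuratowski--Mazurkiewicz lemma they have a common point. So, for every large $R_0$, some solution with $\kappa\le\kappa_0$ satisfies $\xi>k>\eta>0$ until it reaches $\xi=\eta=k$ and $R=R_0$.

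{\em Step 4: the limit $R_0\to\infty$.} Consider such a solution where $R\ge120$. If $R(k-\eta)=60$, then $\eta\ge\frac12$ and $N\ge R/2$, so $-\dot\eta\ge-9+30>0$. Thus $R(k-\eta)$ can cross the level $60$ only upwards. It ends at $0$, so it stays below $60$. If $R(\xi-k)=60$, then $\xi\le\frac72$ and $\dot\xi\ge3\xi-3\xi^2+30>0$, and the same reasoning applies. Hence
\begin{equation}\label{decay}
0\le\xi-k\le60/R,\qquad 0\le k-\eta\le60/R\qquad\text{where }R\ge120.
\end{equation}
Let $(k,\kappa)$ be a limit of these parameters as $R_0\to\infty$. The corresponding solution satisfies $\xi\ge k\ge\eta\ge0$ and \eqref{decay}. As in Step 1, $\eta$ cannot vanish and $R$ cannot stay bounded. By \eqref{decay}, the solution exists for all $\ell$, and $R$ is comparable to $e^{2k\ell/3}$ for large $\ell$. By \eqref{bottom} and \eqref{decay}, $\kappa>0$. The torsion is nonzero, since otherwise $\xi\equiv\eta\equiv k$. This proves i).

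Let $y_j$ be the $j$-th derivative of $(\xi-k,\eta-k)$. We show by induction that $y_j=O(1/R)$. Assume this for all lower orders. Differentiating \eqref{ode} $j-1$ and $j$ times gives $y_j=O(1)$ and $\dot y_j=k^{4/3}R\,y_j+O(1)$. A bounded solution of the last equation must be $O(1/R)$. It follows that $A=A_\infty P^k(1+O(P^{-2k/3}))$, with the same bound for all $\ell$-derivatives of the remainder, and likewise for $B$. So $A_t,B_t$ converge smoothly on $P>0$ as $t\to0$. Their evolution equations control the $t$-derivatives, and ii) follows.
\end{proof}

\section{Compact solutions near the soliton}\label{compsect}
Let $(M,\omega_0,\Psi_0)$ be a compact Calabi--Yau threefold, so that $(\omega_0,\Re\Psi_0)$ is a torsion-free $\SU(3)$-structure. Assume that $\omega_0$ and $\Re\Psi_0$ pull back to zero on an embedded 3-sphere $\Sigma$. For a special Lagrangian sphere, this is a choice of the phase of $\Psi_0$.

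\subsection{The background}
\begin{lemma}\label{insert}
After a homothety, there are a symplectic form $\varpi\in[\omega_0]$ and adapted forms $\bar\psi_t\in[\Re\Psi_0]$, for small $t<0$, with the following properties. The form $\varpi\W ds+\bar\psi_t$ equals $\Phi_t$ on a fixed neighbourhood of $\Sigma$, and it is smooth up to $t=0$ away from $\Sigma$.
\end{lemma}
\begin{proof}
Parametrize the quadric $\{Z\in\C^4:Z\cdot Z=1\}$ by $Z=\cosh u\,p-i\sinh u\,\mathsf n_0$. It has the holomorphic volume form
\[
\Psi=(du+i\alpha^0)\W(\sinh u\,v^1+i\cosh u\,\alpha^1)\W(\sinh u\,v^2+i\cosh u\,\alpha^2).
\]
Its real part is $d(A^0v^{12}-B^0\alpha^{12})$, where $A^0,B^0$ are the first two functions in \eqref{stenzel}.

The Ricci-flat metric and the minimal submanifold $\Sigma$ are real analytic. Rescale so that $\Sigma$ has the volume of $\St$. By the Morrey--Grauert theorem there is an analytic diffeomorphism $\Sigma\to\St$. Moser's argument, with the gradient of a solution of Poisson's equation, makes it volume preserving and keeps it analytic. Its complexification identifies a neighbourhood of $\Sigma$ with a neighbourhood of $\St$ in the quadric. For the right orientation, it also identifies $\Psi_0$ with $\Psi$, since these holomorphic forms agree on $\Sigma$.

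As $\Sigma$ is analytic and Lagrangian, a local K\"ahler potential can be made to vanish to first order along $\Sigma$ by subtracting a pluriharmonic function. Such potentials are unique. They thus define a potential $\phi$ near $\Sigma$, comparable to the squared distance from $\Sigma$. Replace $\phi$ by a regularized maximum of $\phi-\epsilon^2$ and $\epsilon(|Z|^2-1)$, with $\epsilon$ small. We obtain a K\"ahler form $\varpi\in[\omega_0]$ which near $\Sigma$ equals $d(P\alpha^0)$, with $P$ a positive multiple of $\sinh2u$. So $(\varpi,\Re\Psi_0)$ has the form \eqref{ansatz} on some set $\{P<P_0\}$.

Choose $\bar A$ with positive derivative, equal to $A_\infty P^k$ for small $P$ and to $A^0$ near $P_0$. Put $\bar A_t=\bar A+\chi\,(A_t-A_\infty P^k)$, where $\chi(P)$ is a cutoff with small support, equal to $1$ near $0$. Define $\bar B_t$ likewise. Theorem \ref{soliton} and Lemma \ref{cohom} show that these functions define the required $\bar\psi_t$, extended by $\Re\Psi_0$ to the rest of $M$.
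\end{proof}

With $W=-2\nabla\log f$, this is a background whose error $E$ vanishes near $\Sigma$. For small $\e>0$, let $M_\e$ denote $M$ with the background given by $(\e^{-3/k}\varpi,\e^{-3}\bar\psi_{\e^2t})$, for $t\in[-1,0)$. This change is a parabolic rescaling followed by a dilation of $s$. Let $M_0$ be $Y$ with the background $\Phi_t$.

On $Y$, put $r=P^{k/3}$. By \eqref{selfsim}, $M_\e$ agrees with $M_0$ on $\{r\le c/\e\}$. Extend $r$ to a positive smooth function on $M\smallsetminus\Sigma$, and rescale it as a length on $M_\e$. Put
\[
\vr=(r^2+|t|)^{1/2}.
\]
By \eqref{selfsim} and Theorem \ref{soliton} ii), these backgrounds have bounded geometry at the scale $\vr$, uniformly in $\e$. In other words, the injectivity radius, the curvature, $\tau(\fb)$, $W$, $E$, $\partial_t\fb$ and their derivatives obey the bounds in powers of $\vr$ dictated by scaling. The derivatives of $r$ obey them where $r^2\ge|t|$.

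For a weight $v$, let $\|T\|_{(v)}$ be the supremum of $v^{-1}$ times the scale-invariant parabolic $C^{1/2}$ norm of $T$ on backward cylinders of radius $c\vr$, truncated at $t=-1$. For a number $K\in(1,2)$ chosen below, put
\[
w=\frac{\vr^K}{(1+\vr)^{K-1}},\qquad \|\beta\|_\cX=\sum_{j=0}^2\|\nabla^j\beta\|_{(w\vr^{-j})},\qquad \|F\|_\cY=\|F\|_{(w\vr^{-2})}.
\]
Let $\cX_0$ be the analogue of $\cX$ for 2-forms at the single time $t=-1$.

\subsection{The linear problem}
\begin{lemma}\label{linear}
There are $K\in(1,2)$ and a finite-dimensional space $\cU$ of smooth 2-forms with compact support in $Y$ such that, for small $\e\ge0$, the problem
\[
(\partial_t-L)\beta=F,\qquad \beta(-1)=\beta_0+u
\]
on $M_\e$ has a solution $(\beta,u)\in\cX\times\cU$ depending linearly on $(\beta_0,F)\in\cX_0\times\cY$, with a bound independent of $\e$. For $\e=0$ the solution is unique.
\end{lemma}
\begin{proof}
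A solution satisfies $(\partial_t-\Delta)|\beta|^2\le C\vr^{-2}|\beta|^2+\vr^2|F|^2$. Let $v$ be $w$ or $\vr^2$, and let $\hat v$ be the same expression with $r$ in place of $\vr$. On the region $r^2\ge C_0|t|$, we have
\[
(\partial_t-\Delta-C\vr^{-2})\big(\hat v^2(2+C_0t/r^2)\big)\ge(C_0-C')\,\hat v^2/r^2,
\]
with $C'$ independent of $C_0\ge1$. Fix $C_0=C'+1$, and call $\{r^2\le C_0|t|\}$ the {\em core}. On every interval $[-1,t']$, the maximum principle gives
\begin{equation}\label{outer}
\sup\frac{|\beta|}{v}\le C\Big(\sup_{t=-1}\frac{|\beta|}{v}+\sup\frac{\vr^2|F|}{v}+\sup_{\rm core}\frac{|\beta|}{v}\Big),
\end{equation}
with $C$ independent of $t'$. On $Y$ we use solutions of polynomial growth, which exist and are unique by bounded geometry.

{\em The case $\e=0$.} Let $\cZ$ be the completion of $C_c^\infty$ in the norm $\sup|b|/\vr^2$ at $t=-1$. For a solution $\beta$, put $b_j=16^jD_{2^{-j}}^*\beta(-4^{-j})$. Then $\|b_j\|_\cZ$ is the supremum of $|\beta|/\vr^2$ at time $-4^{-j}$. By \eqref{selfsim},
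\[
b_{j+1}=Sb_j+g_j,\qquad \|g_j\|_\cZ\le C\,2^{(2-K)j}\|F\|_\cY,
\]
where $S$ is a fixed bounded operator on $\cZ$ and $g_j$ is the contribution of $F$. Take $F=0$ and $v=\vr^2$ in \eqref{outer}. We get
\[
\|S^jb\|\le C\|b\|+C\sup\big\{|\beta|/\vr^2\ :\ r^2\le C_0|t|,\ -\tfrac12\le t\le-4^{-j}\big\},
\]
with $C$ independent of $j$. By interior estimates, the last term is a compact seminorm of $b$. So the measures of noncompactness of the powers $S^j$ are bounded. The essential spectral radius is the limit of their $j$-th roots \cite{Nus}, and is therefore at most $1$.

Choose $K$ so that $S$ has no spectrum on the circle of radius $2^{2-K}>1$. The spectral projection $\Pi$ for the exterior of this circle has finite rank. Summing the recursion forwards on $\ker\Pi$ and backwards on ${\rm im}\,\Pi$, we see that $\|b_j\|=O(2^{(2-K)j})$ if and only if
\begin{equation}\label{cond}
\Pi b_0+\sum_{j\ge0}S^{-j-1}\Pi g_j=0.
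\end{equation}
In that case the constant is at most $C(\|b_0\|+\|F\|_\cY)$. Choose $\cU\subset C_c^\infty$ which $\Pi$ maps isomorphically onto ${\rm im}\,\Pi$. Every $\beta\in\cX$ has the above growth, so \eqref{cond} determines $u$ uniquely. Conversely, for this $u$ we have $|\beta|\le Cw(\|\beta_0\|_{\cX_0}+\|F\|_\cY)$ on the core. By \eqref{outer} this holds everywhere, and the Schauder estimates bound $\|\beta\|_\cX$.

{\em The case $\e>0$.} We use cutoffs which are fixed functions of $x=\log r/|\log\e|$. Split the data into a part supported in $x\le\frac35$ and a part supported in $x\ge\frac25$. Solve for the first part on $Y$, and cut the solution off in $\frac35\le x\le\frac45$. Solve for the second part on $\{r^2\ge C_0\}\subset M_\e$ with zero boundary values, where the barrier above gives a uniform bound. Cut this solution off in $\frac15\le x\le\frac25$. The sum has the correct initial value. It solves the equation up to a commutator, which has operator norm $O(1/|\log\e|)$ as a map into $\cY$. A Neumann series removes this error.
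\end{proof}

For $\e=0$, we write $u=\cR(\beta_0,F)$. Using Duhamel's formula on $[-1,-\frac12]$ and the barrier afterwards, the same proof gives
\begin{equation}\label{L1}
|u|+\sup\frac{|\beta|}{w}\le C\Big(\sup\frac{|\beta_0|}{w}+\int_{-1}^{-1/2}\sup_Y\frac{|F|}{w}\,dt+\sup_{t\ge-1/2}\frac{\vr^2|F|}{w}\Big).
\end{equation}

\subsection{The nonlinear problem}
\begin{proposition}\label{stable}
For small $\e\ge0$, there is a continuous map $\cF_\e$ from a ball of fixed radius about $0$ in $\cX_0\times\cY$ to $\cU$ such that
\begin{equation}\label{forced}
\partial_t\beta=L\beta+\cQ(\beta)+E+F,\qquad \beta(-1)=\beta_0+\cF_\e(\beta_0,F)
\end{equation}
has a small solution $\beta\in\cX$ on $M_\e$. The map $\cF_0$ is smooth, with $\cF_0(0)=0$ and differential $\cR$. If $\beta_z$ is a small family supported in a compact subset of $Y$, then $\cF_\e(\beta_z,0)\to\cF_0(\beta_z,0)$ as $\e\to0$.
\end{proposition}
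\begin{proof}
The form $E$ is supported where $\vr$ is comparable to $1/\e$, and $|E|\le C/\vr$. Hence $e=(t+1)E$ tends to $0$ in $\cX$, and $E-(\partial_t-L)e=-(t+1)(\partial_t-L)E$ tends to $0$ in $\cY$. Since $w\le\vr$, the map $\cQ$ is smooth from a ball in $\cX$ to $\cY$, with uniform bounds, and it vanishes to second order. Lemma \ref{linear} and the contraction principle, applied to $\beta-e$, now give $\beta$ and $\cF_\e$.

Let $\e_j\to0$ and $z_j\to z$. By the Arzel\`a--Ascoli theorem, the solutions subconverge locally to a small solution in $\cX$ on $Y$, with initial value in $\beta_z+\cU$. By the uniqueness in Lemma \ref{linear}, this limit is the fixed point for $\e=0$. The last assertion follows.
\end{proof}

\section{Warped initial data}\label{warpsect}
The correction $\cF_\e$ in \eqref{forced} need not preserve the warped form. So we look for warped data at which it vanishes, in a way that survives perturbation. First variations may not be enough, and we use the second-order method familiar from control theory \cite[Ch.~20]{AS}. In this section $\e=0$, and $\Phi=\Phi_{-1}=\varpi\W ds+\psi$.

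A {\em control} is a pair formed by a 3-form $\sigma$ on $Y$ and a vector field $X$ on $Y\times\R$, both smooth and compactly supported. Put
\[
\beta_0(\sigma,X)=\beta[\sigma]+\int_0^1(e^{aX})^*\iota_X(\Phi+d\beta[\sigma])\,da,\qquad \mathcal G(\sigma,X)=\cF_0(\beta_0(\sigma,X),0).
\]
For small controls, $\Phi+d\beta_0=(e^X)^*(\Phi+d\beta[\sigma])$ is isomorphic to a warped structure. The differential of $\mathcal G$ at $0$ is $\cR(\beta[\sigma]+\iota_X\Phi,0)$. Let $I\subset\cU$ be its image. For $X=0$, the quadratic Taylor term of $\mathcal G$ is
\[
\mathcal H(\sigma)=\cR(0,\cQ_2(\beta)).
\]
Here $\cQ_2$ is the quadratic part of $\cQ$, and $\beta$ is the solution in Lemma \ref{linear} with data $(\beta[\sigma],0)$.

Let $\Lambda\in\cU^*$, and let $F$ vanish for $t\ge-\frac12$. By \eqref{cond}, $\Lambda\cR(\beta_0,F)$ is a bounded functional of $S\beta_0+g_0\in\cZ$. It is thus given by a measure at time $-\frac14$. Evolving this measure backwards by the adjoint equation, we obtain a smooth 2-form $\zeta(t)$, $-1\le t\le-\frac12$, with
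\begin{equation}\label{adjoint}
\Lambda\cR(\beta_0,F)=\int_Y\langle\zeta_0,\beta_0\rangle\,dV_h+\int_{-1}^{-1/2}\!\!\int_Y\langle\zeta,F\rangle\,dV_h\,dt
\end{equation}
for compactly supported data. Here $\zeta_0=\zeta(-1)$, and $\int|\zeta_0|\vr^2dV_h<\infty$.

\begin{lemma}\label{nonzero}
If $\Lambda\ne0$ annihilates $I$, then $\zeta_0\in\Omega^2_{14}$, and its $\Lambda^2_8$-component does not vanish identically.
\end{lemma}
\begin{proof}
Varying $X$ shows that $\zeta_0\in\Omega^2_{14}$. Write $\zeta_0=\zeta'+\zeta''\W ds$, with $\zeta',\zeta''$ forms on $Y$. Then $\zeta'\perp\omega$. Suppose that $\zeta'\in\Omega^2_6$, so that $*_h\zeta'=f^{-1}\zeta'\W\varpi$. Varying $\sigma$ gives $\int d\sigma\W f^{-1}\zeta'=0$. Hence $d(f^{-1}\zeta')=0$, and so $d{*_h\zeta'}=0$.

This system is elliptic. Estimates at the scale $\vr$ and the integral bound on $\zeta_0$ give $|\zeta'|\le C\vr^{-8}$. For large $r$, the function $f$ is comparable to $r^{3/k-2}\ge r^{-1}$, and $|P\alpha^0|\le Cfr$. By Stokes' theorem,
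\[
\int_{r\le r_0}f^{-1}|\zeta'|^2dV_h=\int_{r=r_0}(f^{-1}\zeta')^2\W P\alpha^0=O(r_0^{-9}).
\]
Thus $\zeta'=0$. Since $\Lambda^2_{14}$ contains no nonzero decomposable form, $\zeta_0=0$. But $\cR(u,0)=-u$ for $u\in\cU$, so $\Lambda=0$, a contradiction.
\end{proof}

\begin{lemma}\label{hessian}
Let $\sigma^\lambda$ be the wave defined by $\gamma=b\cos\vartheta\,\omega_2+\sin\vartheta\,\gamma_-$, where $b$ is a function and $\gamma_-$ is a section of $\Lambda^-$. If $\Lambda$ annihilates $I$, then
\[
\lim_{\lambda\to\infty}\lambda\,\Lambda\mathcal H(\sigma^\lambda)=-\frac13\int_Y\frac{b}{|d\Theta|}\,\langle\zeta_0,\gamma_-\rangle\,dV_h.
\]
\end{lemma}
\begin{proof}
We first compute in the flat background $dx\W\Omega+\Re\Psi$ on $\R\times\C^3$. Let $\beta(x)$ be of type $(1,1)$, and put $\gamma=\beta'$. Define $n$ by $(\Omega+\gamma)^3=n^3\Omega^3$. Then $n=1+m+O(|\gamma|^2)$, where $m=\frac13\langle\gamma,\Omega\rangle$. The perturbed structure is $n\,dx\W\widetilde\Omega+\Re\Psi$, where $\widetilde\Omega=(\Omega+\gamma)/n$ has constant volume. So $d{*\f}=dx\W\widetilde\Omega\W\widetilde\Omega'$, and
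\[
\tau=n^{-1}\widetilde\Omega'=n^{-2}\gamma'-n^{-3}n'(\Omega+\gamma).
\]
The linear part of $\tau$ is $\gamma'-m'\Omega$. Restricting the identity $L\beta=\gamma'$ to $\C^3$, we get $V=m'\partial_x$, and so $\iota_Vd\beta=m'\gamma$. As $\Omega\in\Lambda^2_7$, we conclude that
\begin{equation}\label{Q2}
\cQ_2(\beta)\equiv-2m\gamma'\pmod{\Lambda^2_7}.
\end{equation}
We apply this with $dx=e^1$ and $\Omega=f\,e^2\W ds+\omega_2$. The form $\gamma$ in the statement is of type $(1,1)$, and $m=\frac23b\cos\vartheta$. The mean of $-2m\gamma'$ over $\vartheta$ is $-\frac23b\,\gamma_-$.

Return to $Y$, and put $t'=t+1$. Let $\hat\beta=-\mu^{-1}e^{-\mu^2t'}\gamma'(\lambda\Theta)$, cut off in time so as to vanish for $t\ge-\frac12$. Then $(\partial_t-L)\hat\beta=O(e^{-c\lambda^2t'})$, and $\hat\beta(-1)=\beta[\sigma^\lambda]+O(\lambda^{-2})$ by \eqref{wave}. These errors have compact support. A space derivative costs a factor $\lambda$, and a time derivative a factor $\lambda^2$. By \eqref{L1} and the Schauder estimates, the exact linear solution $\beta$ satisfies
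\[
|\nabla^j(\beta-\hat\beta)|\le C\lambda^{-2}\,w\vr^{-j}\,(\lambda^{-2}+t')^{-j/2},\qquad j\le2.
\]
Using \eqref{L1} again, we get $\mathcal H(\sigma^\lambda)=\cR(0,\cQ_2(\hat\beta))+O(\lambda^{-2})$. By \eqref{Q2},
\[
\cQ_2(\hat\beta)\equiv\mu e^{-2\mu^2t'}(-2m\gamma')(\lambda\Theta)+O(e^{-c\lambda^2t'})
\]
modulo the bundle $\Lambda^2_7$ of $\Phi$. Insert this in \eqref{adjoint}. Replacing $\zeta(t)$ by $\zeta_0\in\Omega^2_{14}$ costs $O(\lambda^{-3})$. The time integral gives the factor $1/(2\mu)$, and the oscillating factor converges weakly to its mean.
\end{proof}

\begin{proposition}\label{transverse}
There is a family of controls $(\sigma_z,X_z)$, with $\beta_z=\beta_0(\sigma_z,X_z)$ arbitrarily small in $\cX_0$ and supported in a common compact set, such that $z\mapsto\cF_0(\beta_z,0)$ is a diffeomorphism from $\D$ onto a neighbourhood of $0$ in $\cU$.
\end{proposition}
\begin{proof}
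It suffices to find a finite-dimensional space of controls on which $\mathcal G$ has regular zeros arbitrarily near $0$. Fix a space $\mathcal C$ of controls which $D\mathcal G(0)$ maps isomorphically onto $I$. If $I=\cU$, we are done.

Otherwise, regard $\cU/I$ as the dual of the annihilator of $I$. By Lemma \ref{nonzero}, it has a basis $v_1,\dots,v_d$ of the form $v_i(\Lambda)=\langle\zeta_0(p_i),\gamma_i\rangle$, where $\gamma_i\in\Lambda^-$ for some unit covector at $p_i$. Take waves $\sigma^\lambda_{i,\pm}$ as in Lemma \ref{hessian}, supported in $2d$ disjoint small balls near the points $p_i$. The sum
\[
\sigma(x)=\sum_i\big(x_{i,+}\sigma^\lambda_{i,+}+x_{i,-}\sigma^\lambda_{i,-}\big),\qquad x\in\R^{2d},
\]
is again such a wave. Modulo $I$, the quadratic map $\lambda\mathcal H(\sigma(x))$ thus converges to $\sum_i(x_{i,+}^2v_{i,+}+x_{i,-}^2v_{i,-})$. Choosing the sign and size of $b$ on each ball, we can make $v_{i,\pm}$ as close to $\pm v_i$ as we like. The map $\sum(x_{i,+}^2-x_{i,-}^2)v_i$ has a regular zero at $(1,\dots,1)$, and regular zeros persist under perturbation.

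Consider $\mathcal G(c+(\sigma(x),0))$, with $c\in\mathcal C$, and fix a complement of $I$ in $\cU$. By the implicit function theorem, the $I$-component vanishes exactly when $c=c(x)$. By \eqref{adjoint} and integration by parts, $Dc(0)$ decays faster than any power of $\lambda$. The remaining equation, with values in $\cU/I$, has no linear term. Its quadratic term is $\mathcal H(\sigma(x))+o(\lambda^{-1})$, because the norms of the waves grow polynomially in $\lambda$. Fix $\lambda$ so large that this quadratic term has a regular zero. Replacing $x$ by $ax$, dividing by $a^2$ and letting $a\to0$, we obtain regular zeros of $\mathcal G$ arbitrarily near $0$.
\end{proof}

\section{Laplacian flow starting from Riemannian products}\label{prodsect}
Let $(M,\varpi)$ be any compact symplectic 6-manifold. We shall make $f$ constant by adding rapid oscillations to $\psi$. The first lemma says that the flow forgets such oscillations. Its proof follows the treatment of rough data by Koch and Lamm \cite{KL}; see \cite{LiLi} for torsion-free backgrounds. We need the threshold to be independent of the background.

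\begin{lemma}\label{relax}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $\f_z(t)$, $0\le t\le t_1$, be a family of Laplacian flows, regarded as backgrounds with $W=0$ and $E=0$. Let $\beta^j_z$ be families of 2-forms such that
\[
\sup|\beta^j_z|\to0,\qquad \limsup_j\,\sup|\nabla\beta^j_z|\le\epsilon_0.
\]
Then, for large $j$, the solution of \eqref{eq} starting from $\beta^j_z$ exists on $[0,t_1]$, and its value at $t_1$ tends to $0$ in $C^\infty$.
\end{lemma}
\begin{proof}
Rescaling does not change $|\nabla\beta|$. So we may assume that $t_1\ge1$, and that on $[0,1]$ the backgrounds are nearly Euclidean at unit scale. The constants below are then absolute. Let $[\beta]$ be the supremum of the scale-invariant parabolic $C^{1/2}$ norms of $\nabla\beta$ and $\sqrt t\,\nabla^2\beta$ on backward cylinders of radius $\sqrt t/2$.

Write $\beta=\beta'+\beta''$, where $\beta'$ solves the linear equation with the same initial value. The maximum principle for $|\beta'|^2+|\nabla\beta'|^2$ and interior estimates give $[\beta']\le C\epsilon_0$. While $[\beta]$ is small, the scale-invariant norm of $\sqrt t\,\cQ(\beta)$ is at most $C[\beta]^2$. Duhamel's formula gives $|\beta''|\le C\sqrt t\,[\beta]^2$, and the Schauder estimates give $[\beta'']\le C[\beta]^2$. Thus $[\beta]\le C\epsilon_0+C[\beta]^2$. For small $\epsilon_0$, a continuity argument shows that the solution exists on $[0,1]$, with $[\beta]\le2C\epsilon_0$.

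As $j\to\infty$, we have $\beta'\to0$ uniformly. By interior regularity, any sequence of these solutions subconverges smoothly on $(0,1]$. The limit has zero initial value. So it satisfies $[\beta]\le C[\beta]^2$, and it vanishes. Continuous dependence on $[1,t_1]$ completes the proof.
\end{proof}

\begin{lemma}\label{nash}
There is $\epsilon_1>0$, depending only on $M$, with the following property. Let $\psi_z$ be a family of adapted forms, and let $q_z$ be a family of functions with $0<q_z\le\epsilon_1$. Then there are families $\beta^j_z\in\Omega^2(M)$, satisfying the hypotheses of Lemma \ref{relax} with respect to $\varpi\W ds+\psi_z$, such that $\psi_z+d\beta^j_z$ is adapted and
\[
\nu(\psi_z+d\beta^j_z)=e^{-q_z}\nu(\psi_z).
\]
\end{lemma}
\begin{proof}
We omit $z$. Fix coordinate balls $U_1,\dots,U_m$ covering $M$, a coordinate function $\Theta_i$ on each, and $0\le\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$. The space of $\varpi$-compatible complex structures at a point is contractible. So the spaces $\Lambda^-$ defined by $d\Theta_i$ have orthonormal frames depending smoothly on the point of $U_i$ and on the value of the adapted form there.

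{\em An approximate solution.} Let $y$ be a small element of a finite-dimensional space of smooth functions, to be chosen below. Define smooth functions $a_i\ge0$ by $1-a_i^2=e^{-2\chi_i^2(q+y)}$. Put $\psi_0=\psi$ and $\psi_i=\psi_{i-1}+d\beta[\sigma_i]$. Here $\sigma_i$ is the wave for $\psi_{i-1}$ with phase $\Theta_i$ and frequency $\lambda^i$, whose coefficients $\gamma_1,\gamma_2$ are $\sqrt2\,a_i$ times the first two elements of the frame.

By induction, $\nabla^l\psi_i=O(\lambda^{il})$. So \eqref{wave} still gives $\psi_i=\psi_{i-1}+e^1\W\gamma+O(\lambda^{-1})$. By \eqref{volloss},
\begin{equation}\label{almost}
\log\big(\nu(\psi_m)/\nu(\psi)\big)=-q-y+O(\lambda^{-1}).
\end{equation}
This estimate and its derivatives in $y$ hold in the norm
\[
|g|_*=\sup|g|+\lambda^{-m/2}[g]_{C^{1/2}},
\]
in which $\psi_m$ and its $y$-derivatives are bounded. Moreover, $\beta=\sum\beta[\sigma_i]$ satisfies $|\beta|=O(\lambda^{-1})$ and $|\nabla\beta|\le Cm\sqrt{\epsilon_1}+O(\lambda^{-1})$, with $C$ absolute.

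{\em The correction.} For a function $u$, put
\[
\mathcal N(u,y)=\log\big(\nu(\psi_m+d\beta[uf\psi_-])/\nu(\psi)\big)+q,
\]
where $f$ and $\psi_-$ are those of $\psi$. We have $\beta[uf\psi_-]=\iota_{\nabla u}\psi+O(u)$, and the variation of $\log\nu$ along $\mathcal L_{\nabla u}\psi$ is $\Delta u$, computed with $h$. Hence $\mathcal A=D_u\mathcal N(0,0)$ is a scalar second order operator with coefficients bounded in $|\cdot|_*$. Its leading coefficients are within $Cm\sqrt{\epsilon_1}$ of those of $\Delta$.

Take $p=24m$. If the constant $H$ is large, then the metric $Hh$ is nearly Euclidean on unit balls. The Calder\'on--Zygmund estimate gives
\[
\|\nabla^2u\|_p+H^{1/2}\|\nabla u\|_p+H\|u\|_p\le C_p\|(\Delta-H)u\|_p,
\]
with $C_p$ depending only on $p$. Choose $\epsilon_1$ small in terms of $m$, $C_p$ and $\epsilon_0$, and then choose $H$ large. Then $\mathcal A-H:W^{2,p}\to L^p$ is invertible, uniformly in $\lambda$. The inclusion $W^{2,p}\to L^p$ is a norm limit of finite rank operators $T$ with smooth image. Fix $T$ such that $\mathcal A-HT$ is still uniformly invertible, and let $y$ range in the image of $T$. By \eqref{almost}, the differential of $u\mapsto\mathcal N(u,HTu)$ at $0$ is $\mathcal A-HT+O(\lambda^{-1})$, which is uniformly invertible too.

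Suppose that this differential sends $u$ to $g$. Then $\|u\|_{C^{1,1/2}}\le C\|u\|_{W^{2,p}}\le C|g|_*$. Apply the Schauder estimate on balls of radius $\lambda^{-m}$ to $u$ minus an affine function. This gives
\[
|\nabla^2u|_*\le C\big(|g|_*+\lambda^{6m/p}\|u\|_{W^{2,p}}\big)\le C\lambda^{1/4}|g|_*.
\]
So the inverse has norm $O(\lambda^{1/4})$ with respect to $\|u\|_*=\sum_{l\le2}|\nabla^lu|_*$. The second differential is bounded in these norms, and $|\mathcal N(0,0)|_*=O(\lambda^{-1})$. The contraction principle yields a solution of $\mathcal N(u,HTu)=0$ with $\|u\|_*=O(\lambda^{-3/4})$, continuous in $z$. By elliptic regularity, it is a family of smooth functions. The forms $\sum\beta[\sigma_i]+\beta[uf\psi_-]$, with $\lambda\to\infty$, have the required properties.
\end{proof}

\begin{theorem}\label{approx}
Let $\f_z(t)$, $0\le t\le t_1$, be a family of Laplacian flows starting from closed warped $\G_2$-structures $\varpi\W ds+\psi_z$. Then there are families of adapted forms $\psi^j_z\in[\psi_z]$, with constant warping function, whose Laplacian flows exist on $[0,t_1]$. At time $t_1$, these flows are isomorphic to $\f_z(t_1)+d\gamma^j_z$, for families of 2-forms $\gamma^j_z$ tending to $0$ in $C^\infty$.
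\end{theorem}
\begin{proof}
Choose a constant $c>0$ with $c\,\varpi^3<\nu(\psi_z)$ for all $z$. Choose an integer $l$ such that $q_z=\frac1l\log\big(\nu(\psi_z)/c\,\varpi^3\big)\le\epsilon_1$. Apply Lemmas \ref{nash} and \ref{relax} $l$ times, always with this $q_z$, taking as background the flows obtained at the previous stage. At each stage, the flows at time $t_1$ change by a family of diffeomorphisms and by the differential of a 2-form. This 2-form can be made arbitrarily small once the previous stages are fixed. The final initial data satisfy $\nu=c\,\varpi^3$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $(M,\omega_0,\Psi_0)$ be a compact Calabi--Yau threefold containing an embedded 3-sphere on which $\omega_0$ and $\Re\Psi_0$ pull back to zero. Then there are a symplectic half-flat $\SU(3)$-structure $(\omega,\psi)$ on $M$ and a constant $a>0$ such that
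\begin{enumerate}[{\rm i)}]
\item the closed $\G_2$-structure $\f=a\,\omega\W ds+\psi$ on $M\times\Su$ is cohomologous to the torsion-free structure $\omega_0\W ds+\Re\Psi_0$;
\item the Laplacian flow starting from $\f$ has a finite maximal time $T$, and for $t$ near $T$
\[
\max|{\rm Scal}|\ge\frac{1}{C(T-t)},\qquad \max|{\rm Rm}|\le\frac{C}{T-t};
\]
\item the lifts of $(T-t)^{-3/2}\f(t)$ to $M\times\R$ converge, in the pointed smooth sense, to the soliton $\Phi_{-1}$ of Theorem \ref{soliton}.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the family $\beta_z$ of Proposition \ref{transverse}. By Proposition \ref{stable}, we can fix $\e>0$ such that $z\mapsto\cF_\e(\beta_z,0)$ has no zero on $\partial\D$ and has nonzero degree. Consequently, for every family $F_z$ small enough in $\cY$, there is $z$ with $\cF_\e(\beta_z,F_z)=0$.

Let $\beta_z(t)$ solve \eqref{eq} on $M_\e$ with initial value $\beta_z$. These solutions exist on a common interval $[-1,t_2]$, with $t_2<0$. Fix $t_1\in(-1,t_2)$. Up to diffeomorphisms, $\fb+d\beta_z(t)$ is a family of Laplacian flows with warped initial data. By Theorem \ref{approx}, there are cohomologous data of the form \eqref{product} whose flows at time $t_1$ are isomorphic to $\fb(t_1)+d(\beta_z(t_1)+\gamma^j_z)$, where $\gamma^j_z\to0$ in $C^\infty$. For large $j$, the solution $\beta^j_z(t)$ of \eqref{eq} with value $\beta_z(t_1)+\gamma^j_z$ at $t_1$ exists on $[t_1,t_2]$. It converges smoothly to $\beta_z(t)$.

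Let $\chi(t)$ be a cutoff equal to $0$ near $[-1,t_1]$ and to $1$ near $t_2$. The form
\[
\tilde\beta^j_z=\beta_z(t)+\chi(t)\big(\beta^j_z(t)-\beta_z(t)\big)
\]
has initial value $\beta_z$. It solves \eqref{eq} with an extra term $F^j_z$, which is supported in $(t_1,t_2)$ and tends to $0$ smoothly. Fix a large $j$, and choose $z$ with $\cF_\e(\beta_z,F^j_z)=0$. By uniqueness, the solution $\beta\in\cX$ of \eqref{forced} equals $\tilde\beta^j_z$ on $[-1,t_2]$. In particular, it equals $\beta^j_z$ near $t_2$. Up to diffeomorphisms, $\fb+d\beta$ therefore continues the flow of the product datum over $[t_2,0)$.

Interior estimates give $|\nabla^ld\beta|\le C_l\,\vr^{K-1-l}$ on $[t_2,0)$, for all $l$. Hence $|{\rm Rm}|\le C\vr^{-2}\le C/|t|$. Since $K>1$, it follows from \eqref{selfsim} that $|t|^{-3/2}D^*_{|t|^{1/2}}(\fb+d\beta)$ converges to $\Phi_{-1}$, smoothly on compact sets. As $\Phi_{-1}$ has nonzero torsion, $\max|{\rm Scal}|\ge c/|t|$. So the flow is singular at $t=0$. It remains to translate time and to undo the rescalings of Section \ref{compsect}, which preserve the form \eqref{product}.
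\end{proof}

\begin{remark}
The initial datum is selected by finitely many equations, and we do not claim that the singularity is stable. Nor do we claim that the solution stays warped for positive times.
\end{remark}

\section{Examples}

\subsection{Quintic threefolds}
Let $M\subset\C\mathbb P^4$ be a generic small real perturbation of the quintic
\[
x_0^3\,(x_1^2+x_2^2+x_3^2+x_4^2-x_0^2)=0.
\]
Then $M$ is smooth. Its real locus has a component $\Sigma\cong\St$, close to the unit sphere in the chart $x_0=1$. Yau's Ricci-flat metric in the hyperplane class is unique, so complex conjugation is an isometry of it. Hence $\Sigma$ is special Lagrangian, and Theorem \ref{main} gives a singular Laplacian flow on $M\times\Su$.

\subsection{Locally homogeneous spaces}
A compact manifold with an $\SU(3)$-structure is {\em locally homogeneous} if its local automorphisms act transitively. In this case, which includes every invariant structure on the solvmanifolds considered in \cite{FR}, immortality needs none of the hypotheses of \cite{FR}. The monotonicity used below is the counterpart of one found for the Type IIA flow in \cite[Sect.~9.3.2]{FPPZ}; see also \cite{Raf}.

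\begin{proposition}
Let $(M,\omega,\psi)$ be a compact, locally homogeneous, symplectic half-flat 6-manifold. Then the Laplacian flow starting from \eqref{product} is immortal, remains a Riemannian product, and satisfies
\[
|\tau(t)|^2\le\frac{|\tau(0)|^2}{1+\frac t6|\tau(0)|^2}.
\]
\end{proposition}
\begin{proof}
Put $\varpi=a\,\omega$. The adapted forms invariant under all local automorphisms of the initial datum are an open subset of a finite-dimensional vector space. For each of them $f$ is constant. By \cite[Prop.~3.8 and Lemma 5.1]{FR}, we then have $\tau=w_2^-$, and $d\tau$ is an invariant closed primitive 3-form on $M$ with $|d\tau|^2\ge\frac14|\tau|^4$. So the flow reduces to an ODE on this set.

Bryant's formulas \cite[Sect.~6]{Bry}
\[
\partial_t\,dV=\tfrac13|\tau|^2dV,\qquad \frac{d}{dt}\int|\tau|^2dV=\int\big(\tfrac23|\tau|^4-2|d\tau|^2\big)dV
\]
now give $\frac d{dt}|\tau|^2=\frac13|\tau|^4-2|d\tau|^2\le-\frac16|\tau|^4$. This proves the estimate. It also shows that $\int|d\tau|^2dt$ is finite on bounded intervals. At each point, $\f(t)$ thus has finite length on bounded intervals in the space of positive 3-forms, which is homogeneous and hence complete. So the solution of the ODE extends to all $t\ge0$.
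\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A.~Agrachev, Yu.~Sachkov, {\em Control theory from the geometric viewpoint}, Springer, 2004.
\bibitem{Bry} R.~L.~Bryant, Some remarks on $\G_2$-structures, {\em Proc. G\"okova Geometry-Topology Conference 2005}, 75--109.
\bibitem{BX} R.~L.~Bryant, F.~Xu, Laplacian flow for closed $\G_2$-structures: short time behavior, arXiv:1101.2004.
\bibitem{FPPZ} T.~Fei, D.~H.~Phong, S.~Picard, X.~Zhang, Geometric flows for the Type IIA string, arXiv:2011.03662.
\bibitem{FY} J.~Fine, C.~Yao, Hypersymplectic 4-manifolds, the $\G_2$-Laplacian flow, and extension assuming bounded scalar curvature, {\em Duke Math. J.} {\bf167} (2018).
\bibitem{FR} A.~Fino, A.~Raffero, Closed warped $\G_2$-structures evolving under the Laplacian flow, arXiv:1708.00222.
\bibitem{Fow} U.~Fowdar, $S^1$-invariant Laplacian flow, arXiv:2007.05130.
\bibitem{HN} M.~Haskins, J.~Nordstr\"om, Cohomogeneity-one solitons in Laplacian flow: local, smoothly-closing and steady solitons, arXiv:2112.09095.
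\bibitem{HY} W.~He, L.~Yan, Pseudolocality of $\G_2$-Laplacian flow, arXiv:2610.38408.
\bibitem{Kha} I.~Khan, $\G_2$-Laplacian flow on complete asymptotically conical manifolds, arXiv:2608.26042.
\bibitem{KL} H.~Koch, T.~Lamm, Geometric flows with rough initial data, {\em Asian J. Math.} {\bf16} (2012).
\bibitem{LaLo} B.~Lambert, J.~D.~Lotay, Spacelike mean curvature flow, {\em J. Geom. Anal.} {\bf31} (2021).
\bibitem{Lau} J.~Lauret, Laplacian solitons: questions and homogeneous examples, arXiv:1703.01853.
\bibitem{LZ} T.-K.~Lee, X.~Zhao, Closed mean curvature flows with asymptotically conical singularities, arXiv:2405.15577.
\bibitem{LiLi} C.~Li, Y.~Li, $C^0$ stability of torsion-free $\G_2$ structures along the Laplacian flow, arXiv:2611.26144.
\bibitem{LW1} J.~D.~Lotay, Y.~Wei, Laplacian flow for closed $\G_2$ structures: Shi-type estimates, uniqueness and compactness, {\em Geom. Funct. Anal.} {\bf27} (2017).
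\bibitem{LW2} J.~D.~Lotay, Y.~Wei, Stability of torsion-free $\G_2$ structures along the Laplacian flow, {\em J. Differential Geom.} {\bf111} (2019).
\bibitem{Nas} J.~Nash, $C^1$ isometric imbeddings, {\em Ann. of Math.} {\bf60} (1954).
\bibitem{Nus} R.~D.~Nussbaum, The radius of the essential spectrum, {\em Duke Math. J.} {\bf37} (1970).
\bibitem{PS} S.~Picard, C.~Suan, Flows of $\G_2$-structures associated to Calabi--Yau manifolds, {\em Math. Res. Lett.} {\bf31} (2024).
\bibitem{PR} F.~Podest\`a, A.~Raffero, On the automorphism group of a symplectic half-flat 6-manifold, {\em Forum Math.} {\bf31} (2019).
\bibitem{Raf} A.~Raffero, Special solutions to the Type IIA flow, arXiv:2107.12264.
\bibitem{Ste} M.~B.~Stenzel, Ricci-flat metrics on the complexification of a compact rank one symmetric space, {\em Manuscripta Math.} {\bf80} (1993).
\bibitem{Sto} M.~Stolarski, Closed Ricci flows with singularities modeled on asymptotically conical shrinkers, arXiv:2202.03386.
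\end{thebibliography}

\end{document}
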